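\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[3]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\supp}{supp}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Bl}{\mathcal{B}}
\newcommand{\Nl}{\mathcal{N}}
\newcommand{\pd}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\dx}{\partial_x}
\newcommand{\ld}{\lambda}
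\newcommand{\Ld}{\Lambda}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\les}{\lesssim}
\newcommand{\cj}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\cb}{\mathbf{c}}
\newcommand{\jb}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\title[Non-uniqueness of smooth solutions to derivative NLS]
{Non-uniqueness of smooth solutions to quadratic derivative nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schr\"odinger equations with quadratic derivative nonlinearities are known to be ill-posed in Sobolev spaces through norm inflation and non-existence of solutions. We show that uniqueness can fail too, even for $C^\infty$ solutions. For $\dt u=i(\pd_1^2-\pd_2^2)u+u\pd_1u$ on $\R^2$, and for a class of non-elliptic equations in every dimension $d\ge2$, each datum in a dense subset of $H^\infty$ has a continuum of solutions in $C^\infty([0,T];H^\infty)$. The proof is a convex integration scheme that converges in $C^\infty$. In the opposite direction, we prove uniqueness for elliptic, possibly fractional, equations with holomorphic nonlinearities, and for polynomial nonlinearities on the line, although these problems are ill-posed in general. For the quadratic equations considered here, this gives a necessary and sufficient condition for uniqueness when $d\ge3$.
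\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the Cauchy problem on $\R^d$ for two quadratic derivative nonlinear Schr\"odinger equations:
\begin{align}
\dt u&=i\Delta_Qu+M(\nabla u,\nabla u),\label{NLS1}\\
\dt u&=i\Delta_Qu+u\,(\cb\cdot\nabla u).\label{NLS2}
\end{align}
Here $u$ is complex-valued, $Q$ is an invertible real symmetric matrix, $M$ is a complex symmetric matrix, and $\cb\in\C^d\setminus\{0\}$. We write $\Delta_Q=\sum Q_{jk}\pd_j\pd_k$ and $M(p,q)=\sum M_{jk}p_jq_k$, and we define $Q(p,q)$ likewise. A \emph{smooth solution} is a solution in $C([0,T];H^\infty)$. It then belongs to $C^\infty([0,T];H^\infty)$. Our aim is to decide whether a smooth solution is determined by its initial value.

Kenig, Ponce, and Vega \cite{KPV93,KPV98} proved local well-posedness for such equations in weighted Sobolev spaces, for definite and indefinite $Q$. Without weights, the linearized equation may violate the Mizohata condition \cite{Miz85}. Christ \cite{Chr03} showed that \eqref{NLS2} with $d=1$ is ill-posed in every $H^s(\R)$. For the fractional equation
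\begin{equation}
\dt u+i|D|^\alpha u=u|D|^\beta u,\label{fNLS}
\end{equation}
Kondo and Okamoto \cite{KoOk26a} proved norm inflation with infinite loss of regularity, on $\R$ in the sharp range $\beta>\max(\frac{\alpha-1}2,0)$ and on $\T$ for all $\alpha,\beta>0$. They also characterized the well-posed semilinear Schr\"odinger equations on $\T$ \cite{KoOk25} and on $\R$ \cite{KoOk26b}, and showed that the other equations have data with no solution. See \cite{KoOk26c} for a system.

Thus two of Hadamard's requirements, existence and continuous dependence, can fail at every regularity. Much less is known about the third. The usual uniqueness proofs rest on the estimates that are lost in the ill-posed case. The uniqueness theorem of Nakanishi and Wang \cite{NaWa25} does apply to ill-posed equations, but within a class of solutions with Fourier support in a half-space. The known non-unique solutions of semilinear dispersive and wave equations are rough; see \cite{Chr05,GMPR26,Pen26,QuZh26}.

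\subsection{Indefinite dispersion}

Let $\|f\|_{H^{s,\vt}}:=\|\jb x^\vt f\|_{H^s}$ and $H^{\infty,\vt}:=\bigcap_sH^{s,\vt}$. We use the following condition:
\begin{equation}
\begin{gathered}
\text{there are linearly independent $\xi_0,\xi_1\in\R^d$ such that}\\
Q(\xi_j,\xi_j)=0\quad\text{and}\quad M(\xi_j,\xi_j)\ne0\quad\text{for }j=0,1.
\end{gathered}
\label{cond}
\end{equation}
It forces $d\ge2$ and $Q$ to be indefinite. Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{cond}, and let $0\le\vt<\frac12$. Let $u_*\in C([0,T];\mathcal S(\R^d))$ be a solution to \eqref{NLS1}, for example $u_*=0$. Let $I\subset(0,T)$ be a nonempty open interval, $s\in\N$, and $\eps>0$. Then there are solutions
\[
u_\zeta\in C^\infty([0,T];H^{\infty,\vt}),\qquad\zeta\in[0,1],
\]
to \eqref{NLS1} with the following properties.
\begin{enumerate}
\item[(i)] $\|u_\zeta(t)-u_*(t)\|_{H^{s,\vt}}<\eps$ for $t\in[0,T]$.
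\item[(ii)] $u_\zeta(t)=u_0(t)$ for $t\in[0,T]\setminus I$. In particular, all $u_\zeta$ have the same initial value.
\item[(iii)] $u_\zeta(t_*)=u_0(t_*)+\zeta g$ for some $t_*\in I$ and $g\in C_c^\infty(\R^d)\setminus\{0\}$ independent of $\zeta$.
\end{enumerate}
Moreover, the data that have a continuum of smooth solutions on some time interval are dense in $H^{\infty,\vt}$.
\end{theorem}

\begin{corollary}\label{cor:Chr}
Assume \eqref{cond} with $M(p,q)=\frac12(\cb\cdot p)(\cb\cdot q)$. Then \eqref{NLS2} has solutions $u_\zeta\in C^\infty([0,T];H^{\infty,\vt})$ satisfying {\rm(i)--(iii)} with $u_*=0$. The data that have a continuum of smooth solutions are dense in $H^\infty$.
\end{corollary}

For instance, this applies to
\[
\dt u=i(\pd_1^2-\pd_2^2)u+u\pd_1u\qquad\text{on }\R^2.
\]
Small smooth solutions of this equation can separate at one time and merge again at a later time. The decay exponent $\frac12$ is sharp: solutions are unique in $C([0,T];H^{\infty,\vt})$ when $\vt>\frac12$ (Proposition \ref{prop:weight}). Hence some condition such as the weights in \cite{KPV98} is needed even for uniqueness.

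To our knowledge, Theorem \ref{thm:main} is the first example of non-uniqueness of $C^\infty$ solutions to the initial value problem for a semilinear dispersive equation with constant coefficients. The closest earlier results concern other types of equations. They are the linear counterexamples of Cohen and Pli\'s (see \cite[Section 13.6]{Hor2}), and the analytic nonlinear equations constructed by M\'etivier \cite{Met93} to show that Holmgren's theorem has no nonlinear version.

We describe the proof. If $Q(\xi,\xi)=0$, the waves with frequencies $\ld\xi$ and $-\ld\xi$ travel in opposite directions, and their product oscillates neither in space nor in time. One collision of two such pulses can therefore add a prescribed small function to the low frequency part of a solution. Since the nonlinearity is holomorphic, a single pulse adds nothing. We use collisions to cancel the error of an approximate solution.

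The pulses have to be created and removed, and this produces a new error. If that error were as large as the pulses, the scheme could only give rough solutions. We therefore create and remove them far away, behind a long flat bump that violates the Mizohata condition. This \emph{amplifier} is small in $H^\infty$, but it multiplies incoming pulses by a large power of $\ld$ and damps outgoing pulses by the same factor. The new error is then smaller than any prescribed power of $\ld$, and the iteration converges in $C^\infty$. No estimate for the flow of the ill-posed equation is needed.

Cancelling an error by a quadratic interaction of fast waves is the basic idea of convex integration \cite{DeSz13}, and the use of short time windows resembles the gluing of Isett \cite{Ise18}. Alternating cancellation with damping recalls the method of Lebeau and Robbiano \cite{LeRo95}. A cascade from infinite frequency gives non-uniqueness for the Navier--Stokes equations with critical data in \cite{CoPa25}. The amplification mechanism is that of \cite{Miz85,Chr03}.

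\subsection{Definite dispersion and the real line}

The next two theorems show that the sign of $Q$ and the dimension both matter. They cover the ill-posed equations of \cite{Chr03}, those of \cite{KoOk26a} with $\beta<\alpha$, and those of \cite{KoOk26b} with polynomial nonlinearities of at least quadratic order.

\begin{theorem}\label{thm:def}
Let $0\le\beta<\alpha$ and $s>\frac d2+\alpha+\beta$. Let $P$ be a real symbol with $P(\xi)\sim|\xi|^\alpha$ or $-P(\xi)\sim|\xi|^\alpha$. Let $\Nl(u)$ be a polynomial without constant term in $m_1(D)u,\dots,m_l(D)u$ {\rm(}and not in their conjugates{\rm)}, where $|m_j(\xi)|\les\jb\xi^\beta$. If two solutions in $C([0,T];H^s)$ to
\begin{equation}
\dt u+iP(D)u=\Nl(u)\label{holo}
\end{equation}
on $\R^d$ or $\T^d$ agree at one time, then they agree on $[0,T]$.
\end{theorem}

\begin{theorem}\label{thm:line}
Let $F$ be a polynomial without constant or linear terms. Then smooth solutions to
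\begin{equation}
\dt u=i\dx^2u+F(u,\dx u,\cj u,\dx\cj u)\label{line}
\end{equation}
on $\R$ are determined by their initial values.
\end{theorem}

Theorems \ref{thm:main} and \ref{thm:def} combine into a criterion.

\begin{corollary}\label{cor:iff}
Let $d\ge3$.
\begin{enumerate}
\item[(i)] Smooth solutions to \eqref{NLS1} are determined by their initial values if and only if $Q$ is definite or $M\in\C Q$.
\item[(ii)] Smooth solutions to \eqref{NLS2} are determined by their initial values if and only if $Q$ is definite.
\end{enumerate}
The same holds for $d=2$, unless $M(\xi,\xi)$, respectively $\cb\cdot\xi$, vanishes on exactly one of the two null lines of $Q$.
\end{corollary}

\begin{remark}
We leave open the exceptional case in $d=2$, the endpoint $\vt=\frac12$, and elliptic equations in $d\ge2$ whose nonlinearity contains $\cj u$.
\end{remark}

\subsection{Notations}

We write $\jb x=(1+|x|^2)^{1/2}$ and $D=-i\nabla$. The norm $\|\cdot\|_\infty$ is the supremum over all variables. The relation $X\les X'$ stands for $X\le CX'$, and $X\sim X'$ for $X\les X'\les X$. We write $f=O_\Ld(a)$ if
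\[
\|\dx^\gamma f\|_\infty\le C_\gamma\,a\,\Ld^{|\gamma|}\qquad\text{for every multi-index }\gamma.
\]
Time derivatives are not involved in this notation.

We use the sharp G\aa rding inequality \cite[Theorem 18.1.14]{Hor3}: if $q\in S^m_{1,0}$ and $\Re q\ge0$, then $\Re(q(x,D)f,f)\ge-C\|f\|_{H^{(m-1)/2}}^2$, where $C$ depends on finitely many seminorms of $q$.

\subsection{Organization of the paper}

Section \ref{sec:step} contains one step of the iteration. Theorem \ref{thm:main} and Corollary \ref{cor:Chr} are deduced from it in Section \ref{sec:nonuniq}. Section \ref{sec:def} treats Theorem \ref{thm:def} and Corollary \ref{cor:iff}, and Section \ref{sec:line} treats Theorem \ref{thm:line}. Appendix \ref{app} shows that the exponent $\frac12$ is sharp.

\section{Reduction of the error of an approximate solution}\label{sec:step}

In this section and the next, we assume \eqref{cond} and fix $\vt\in[0,\frac12)$. We normalize $\xi_j$ so that $v_j:=2Q\xi_j$ is a unit vector. The vectors $v_0,v_1$ are linearly independent. Set
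\[
\F(u):=i\Delta_Qu+M(\nabla u,\nabla u).
\]
We fix an integer $\kappa\ge(d+4)/(\frac12-\vt)$, so that $\kappa\ge12$, and put $A:=3\kappa+26$. With each $N\in2^\N$ we associate
\begin{equation}
\rho:=N^2,\qquad Y:=N^\kappa,\qquad\ld:=N^A,\qquad\tau:=\frac{NY}\ld=N^{-2\kappa-25}.\label{param}
\end{equation}
These are the width and length of the amplifier, the frequency of the pulses, and the length of a time window.

\subsection{Approximate solutions}

Approximate solutions are allowed to jump in time, so we measure the error in integrated form.

\begin{definition}\label{def:adm}
Let $0<T\le1$. A \emph{path} is a map $u:[0,T]\to C_c^\infty(\R^d)$ that is bounded in every $C^m$ norm, and continuous in these norms except at finitely many times. We set
\begin{gather*}
E_u(t,t'):=u(t')-u(t)-\int_t^{t'}\F(u)\,dt'',\qquad\Er(u):=\|E_u\|_\infty,\\
[u]_j:=2|M\xi_j|\,\sup_{t,x}\int_\R|\nabla u(t,x+yv_j)|\,dy\qquad(j=0,1).
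\end{gather*}
A path is \emph{$(N,L)$-admissible} if it is supported in $\{|x|\le N\}$ and
\[
\Er(u)\le N^{-L},\qquad\|\dx^\gamma u\|_\infty\le N^{|\gamma|+1}\quad\text{for }|\gamma|\le2L.
\]
\end{definition}

The rest of this section proves the following proposition.

\begin{proposition}\label{prop:step}
There are constants $L_*,C_0$, and for each integer $L\ge L_*$ a number $N_*(L)$, such that the following holds. Let $N\ge N_*(L)$ be a power of $2$, let $T\in\tau\N$ with $T\le1$, let $j\in\{0,1\}$, and put $N':=N^{L^2}$. To every $(N,L)$-admissible path $u$ with $[u]_j\le\log N$ we can assign an $(N',L+1)$-admissible path $u'$ with these properties.
\begin{enumerate}
\item[(i)] $\sup_t\|u'(t)-u(t)\|_{H^{s,\vt}}\le N^{-1}$ for integers $0\le s\le L/(8A)$.
\item[(ii)] $[u'-u]_j\le C_0L\log N'$ and $[u'-u]_{1-j}\le N^{-1}$.
\item[(iii)] On each window $[t_0,t_0+\tau]\subset[0,T]$ with $t_0\in\tau\Z$, the path $u'$ depends only on the restriction of $u$ to that window.
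\item[(iv)] $u'(t)=K*u(t)+B(t)$ for $t\in\tau\Z\cap[0,T]$. Here $B$ and $K$ do not depend on $u$, $\int K\,dx=1$, and $\supp K\subset\{|x|\le N^{-1}\}$.
\end{enumerate}
\end{proposition}

From now on $L$ is large, and $N$ is large depending on $L$. Implicit constants may depend on $L$, but not on $N$, $T$, $u$, or the window. We write
\[
\xi=\xi_j,\qquad v=v_j,\qquad\mu=M(\xi,\xi)\ne0,\qquad x=x'+yv\quad(x'\perp v).
\]
Note that $\xi\cdot v=2Q(\xi,\xi)=0$ and $2Q(\xi,\nabla)=\pd_y$. Set
\[
J:=L^2(L+1)+A+5,\qquad G:=J\log N.
\]
We fix three real functions $\chi,\eta,k\in C_c^\infty(\R)$:
\begin{itemize}
\item $\chi=1$ on $[-2,2]$ and $\supp\chi\subset[-3,3]$;
\item $\eta$ is odd, supported in $\{1<|y|<2\}$, nonnegative on $(0,\infty)$, and $\int_0^\infty\eta=1$;
\item $\supp k\subset[-1,1]$, $\int k=1$, and $\int r^mk(r)\,dr=0$ for $1\le m<J$.
\end{itemize}
Only $k$ depends on $L$. We put $K(x):=\prod_{l=1}^dN^2k(N^2x_l)$.

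By the Leibniz rule, if $f,g=O_\Ld(a_0)$ and $f-g=O_\Ld(a)$, then
\begin{equation}
\F(f)-\F(g)=O_\Ld\big(\Ld^2(1+a_0)a\big).\label{Lip}
\end{equation}

\subsection{The amplifier and the background}

\begin{lemma}\label{lem:amp}
There is a function $B$ on $[0,1]\times\R^d$, supported in $\{|x'|\le3\rho,\ Y\le|y|\le2Y\}$, such that
\begin{equation}
B,\ \dt B=O_{1/\rho}(G\rho/Y),\qquad\|\dt B-\F(B)\|_\infty\les N^{-J},\label{B1}
\end{equation}
and, for $|x'|\le\rho$,
\begin{equation}
\Big|\,2i\int_0^yM\big(\xi,\nabla B(t,x'+rv)\big)\,dr+G\int_0^{y/Y}\eta(r)\,dr\Big|\les1.\label{B2}
\end{equation}
Moreover, $\sup_t\|B(t)\|_{H^{s,\vt}}\les N^{-2}$ for each $s$, $[B]_{1-j}\les N^{-2}$, and $[B]_j\le CG$ with $C$ independent of $L$.
\end{lemma}

\begin{proof}
Put $\delta:=G\rho/Y\le N^{-2}$ and
\[
B^{(0)}:=\frac{iG}{2\mu Y}\,(\xi\cdot x')\,\chi\Big(\frac{|x'|}\rho\Big)\eta\Big(\frac yY\Big),\qquad
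B^{(m+1)}:=B^{(0)}+\int_0^t\F(B^{(m)})\,dt'.
\]
Then $B^{(0)}=O_{1/\rho}(\delta)$, and \eqref{Lip} gives $B^{(m+1)}-B^{(m)}=O_{1/\rho}(\delta\rho^{-2m-2})$. Let $B:=B^{(J)}$. Since $\F$ is local and $\dt B=\F(B^{(J-1)})$, we obtain the support property and \eqref{B1}.

For $|x'|\le\rho$ we have
\[
\Big|\nabla B-\frac{iG}{2\mu Y}\eta\Big(\frac yY\Big)\xi\Big|\les\frac GY\Big(\frac\rho Y+\rho^{-2}\Big)\le\frac1Y,
\]
which gives \eqref{B2}. Next,
\[
\|B(t)\|_{H^{s,\vt}}\les Y^\vt\delta(\rho^{d-1}Y)^{\frac12}=GN^{d+1}Y^{\vt-\frac12}\le GN^{-3}.
\]
Finally, $|\nabla B|\le CG/Y$ with $C$ independent of $L$, because $N$ is large. A line parallel to $v_j$ meets the support of $B$ in a set of length at most $2Y$. A line parallel to $v_{1-j}$ meets it in a set of length $\les\rho$. This proves the last two bounds.
\end{proof}

Let $u$ be as in Proposition \ref{prop:step} and set $z:=K*u$. Then $z=O_{N^2}(N)$, and $z$ is supported in $\{|x|\le2N\}$. Taylor's formula and the vanishing moments of $k$ give
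\begin{equation}
\|\dx^\gamma(z-u)\|_\infty\les N^{1-2L+2|\gamma|}\qquad(|\gamma|\le2L).\label{moll}
\end{equation}
It follows that $\|E_z\|_\infty\les N^{-L}+N^{6-2L}\les N^{-L}$. We also have $E_z=O_{N^2}(N^6)$. The interpolation inequality $\|\nabla^mf\|_\infty^2\les\|f\|_\infty\|\nabla^{2m}f\|_\infty$ therefore yields
\begin{equation}
E_z=O_{N^2}(N^{3-L/2}).\label{Ez}
\end{equation}

We now fix a window $[t_0,t_1]$, where $t_0\in\tau\Z$ and $t_1=t_0+\tau$. The next lemma moves the whole error in the window to the time $t_0$.

\begin{lemma}\label{lem:back}
There is $z^*$ on $[t_0,t_1]\times\R^d$, supported in $\{|x|\le2N\}$, with $z^*(t_1)=z(t_1)$ and
\begin{equation}
z^*-z=O_{N^2}(N^{3-L/2}),\label{zs}
\end{equation}
such that $Z:=z^*+B$ satisfies
\begin{equation}
Z=O_{N^2}(N),\qquad\dt Z=O_{N^2}(N^6),\qquad\|\dt Z-\F(Z)\|_\infty\les N^{-J}.\label{Z}
\end{equation}
\end{lemma}

\begin{proof}
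Define $z^{(0)}:=z$ and $z^{(m+1)}(t):=z(t_1)-\int_t^{t_1}\F(z^{(m)})\,dt'$. Then $z^{(1)}(t)-z^{(0)}(t)=E_z(t,t_1)$. By \eqref{Ez}, \eqref{Lip}, and $\tau N^5\le N^{-1}$,
\[
z^{(m+1)}-z^{(m)}=O_{N^2}(N^{3-L/2-m}).
\]
Take $z^*:=z^{(J+1)}$, so that $\dt z^*=\F(z^{(J)})$. Then \eqref{zs} holds, and \eqref{Z} holds with $z^*$ in place of $Z$. The supports of $z^*$ and $B$ are disjoint, so $\F(Z)=\F(z^*)+\F(B)$. Now \eqref{Z} follows from \eqref{B1}.
\end{proof}

Define the tube $\Omega:=\{|x'|\le\rho\}$ and the gauge function
\[
\Phi(x):=2i\int_0^yM\big(\xi,\nabla Z(t_0,x'+rv)\big)\,dr.
\]

\begin{lemma}\label{lem:gauge}
In $\Omega$ we have
\begin{equation}
|e^\Phi|\les N,\qquad|e^{-\Phi}|\les N\ \text{ if }|y|\le Y,\qquad|e^\Phi|\les N^{1-J}\ \text{ if }|y|\ge2Y.\label{Phi}
\end{equation}
Moreover, $\nabla\Phi=O_{N^6}(N^6)$ and $|\dx^\gamma e^{\pm\Phi}|\les N^{6|\gamma|}|e^{\pm\Phi}|$.
\end{lemma}

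\begin{proof}
By \eqref{moll} and \eqref{zs}, the contribution of $z^*$ to $\Phi$ has modulus at most $[u]_j+1\le\log N+1$. The contribution of $B$ is given by \eqref{B2}. The integral $\int_0^{y/Y}\eta$ lies in $[0,1]$, vanishes for $|y|\le Y$, and equals $1$ for $|y|\ge2Y$. Since $e^{-G}=N^{-J}$, we obtain \eqref{Phi}.

The sizes and supports of $z^*$ and $B$ give $\Phi=O_{N^2}(N^4)$. Hence $|\dx^\gamma\Phi|\les N^{6|\gamma|}$ for $|\gamma|\ge1$, and the remaining bounds follow.
\end{proof}

\subsection{The equation for the profiles}

A \emph{profile} is a finite family $W=(W_n)_{n\in\Z}$ of functions with compact support in $\Omega$. The range of $n$ will be bounded in terms of $L$. We associate with $W$ the function
\[
V[W]:=\sum_ne^{\nu_n\Phi+in\ld\xi\cdot x}\,W_n,\qquad\nu_0:=2,\quad\nu_n:=1\ \ (n\ne0).
\]
The weight $\nu_0=2$ reflects that the zero mode is produced by pairs of waves. Put $\nabla_n:=\nabla+\nu_n\nabla\Phi$ and
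\begin{align*}
(\Ll W)_n&:=\ld^{-1}\big(iQ(\nabla_n,\nabla_n)W_n+2M(\nabla Z,\nabla_nW_n)\big)\\
&\qquad+2in\,M\big(\xi,\nabla Z-\nabla Z(t_0)\big)W_n,\\
\Bl(W,W')_n&:=\ld^{-1}\sum_{p+q=n}e^{(\nu_p+\nu_q-\nu_n)\Phi}M\big((\nabla_p+ip\ld\xi)W_p,(\nabla_q+iq\ld\xi)W'_q\big).
\end{align*}

\begin{lemma}\label{lem:prof}
Let $t=t_2+\s/\ld$ range in the window, let $W=W(\s,x)$ be a profile, and let $V=V[W]$. Then
\begin{equation}
\dt V-\F(Z+V)+\F(Z)=\ld\,V\big[\big((\pd_\s+n\pd_y)W_n\big)_n-\Ll W-\Bl(W,W)\big].\label{prof}
\end{equation}
If $N^6\le\Ld\le N^7$, $W=O_\Ld(a)$, and $W'=O_\Ld(a')$, then
\begin{equation}
\Ll W=O_\Ld(\ld^{-1}N^{\kappa+9}a),\qquad\Bl(W,W')=O_\Ld(\ld N^2aa').\label{LB}
\end{equation}
The first bound holds for each mode separately.
\end{lemma}

\begin{proof}
On the $n$-th mode, $\nabla$ acts as $\nabla_n+in\ld\xi$. Since $Q(\xi,\xi)=0$, the operator $i\Delta_Q+2M(\nabla Z,\nabla)$ acts as
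\[
iQ(\nabla_n,\nabla_n)+2M(\nabla Z,\nabla_n)-n\ld\pd_y+n\ld\big(2iM(\xi,\nabla Z)-\nu_n\pd_y\Phi\big).
\]
For $n\ne0$ we have $\nu_n\pd_y\Phi=2iM(\xi,\nabla Z(t_0))$. This proves \eqref{prof}.

The first line of $\Ll W$ is $O_\Ld(\ld^{-1}N^{14}a)$. By \eqref{Z}, the second is $O_\Ld(\tau N^8a)$, and $\tau N^8=\ld^{-1}N^{\kappa+9}$. For $\Bl$, note that $\nu_p+\nu_q-\nu_n\in\{0,1,2\}$ when $p+q=n$. The exponential factor is therefore $O_\Ld(N^2)$ in $\Omega$, by Lemma \ref{lem:gauge}.
\end{proof}

\subsection{One collision}

Put $S:=16Y$. The following proposition says that a small slowly varying deviation $e^{2\Phi}w$ from $Z$ can be reduced by a factor $N$ in time $S/\ld$, with a negligible error.

\begin{proposition}\label{prop:coll}
Let $[t_2,t_3]\subset[t_0,t_1]$ with $t_3=t_2+S/\ld$. Let
\[
\Ld\ge N^6,\qquad\Ld':=\Ld N^{1/J}\le N^7,\qquad1\le R\le\rho/3,\qquad0<a\le\ld^{-3}.
\]
Suppose that $w=O_\Ld(a)$ is supported in $\{|x'|\le R,\ |y|\le3Y\}$. Then there are $w'=O_{\Ld'}(a/N)$, supported in $\{|x'|\le3R,\ |y|\le3Y\}$, and $V=O_\ld(a^{1/2})$ on $[t_2,t_3]\times\R^d$, supported in $\{|x|\le NY\}$, such that
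\begin{gather}
\|\dt V-\F(Z+V)+\F(Z)\|_\infty\les\ld N^{2-J},\label{c1}\\
\|V(t_2)-e^{2\Phi}w\|_\infty+\|V(t_3)-e^{2\Phi}w'\|_\infty\les N^{2-J}.\label{c2}
\end{gather}
\end{proposition}

\begin{proof}
In this proof $O(\cdot)$ means $O_{\Ld'}(\cdot)$, and $0\le\s\le S$.

\emph{Step 1: the pulses.} Let $W^{(0)}$ have the three modes
\begin{align*}
W_0^{(0)}&:=w,\\
W_1^{(0)}&:=(a/\ld)^{\frac12}\,\chi(|x'|/R)\,\Ld'k\big(\Ld'(y-\s+8Y)\big),\\
W_{-1}^{(0)}&:=-\frac1{2\mu}(a\ld)^{-\frac12}\,w\Big(x'+\frac{y+\s-8Y}2\,v\Big).
\end{align*}
They satisfy $(\pd_\s+n\pd_y)W^{(0)}_n=0$. With $b:=N^7(a/\ld)^{1/2}$ we have $a\le b\le1$ and $W^{(0)}=O(b)$.

Substitute $r=y-\s+8Y$. Whenever the integrand below is nonzero, $|r|\le1$ and $|y|\le3Y+1$, so that $\s\in[0,S]$. Hence
\begin{equation}
\int_0^S2\ld\mu\,W_1^{(0)}W_{-1}^{(0)}\,d\s=-\int_\R\Ld'k(\Ld'r)\,w\Big(x-\frac r2v\Big)dr=-w+O(a/N).\label{dep}
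\end{equation}
The last step uses Taylor's formula, the moments of $k$, and $(\Ld/\Ld')^J=N^{-1}$.

\emph{Step 2: the iteration.} Define
\[
W^{(m+1)}_n(\s,x):=W_n^{(0)}(\s,x)+\int_0^\s\big(\Ll W^{(m)}+\Bl(W^{(m)},W^{(m)})\big)_n\big(\s',x-n(\s-\s')v\big)\,d\s'.
\]
Only modes with $|n|\le2^m$ occur in $W^{(m)}$. They are supported in $\{|x'|\le3R,\ |y|\le14Y+2^m\s\}$, and hence in $\Omega$.

Put $\epsilon:=\ld^{-1}N^{2\kappa+9}=N^{-\kappa-17}$. Since $a\le\ld^{-3}$, both $S\ld^{-1}N^{\kappa+9}$ and $S\ld N^2b$ are $\les\epsilon$. By \eqref{LB} and induction,
\begin{equation}
W^{(m)}=O(b),\qquad W^{(m+1)}-W^{(m)}=O(\epsilon^{m+1}b).\label{Pic}
\end{equation}
Let $W:=W^{(J)}$ and $V:=V[W]$. The bracket in \eqref{prof} is the difference of the values of $\Ll(\cdot)+\Bl(\cdot,\cdot)$ at $W^{(J-1)}$ and at $W^{(J)}$. It is $O(N^{-J})$ by \eqref{LB} and \eqref{Pic}. With \eqref{Phi}, this gives \eqref{c1}. Also $V=O_\ld(N^2b)$, $N^2b\le a^{1/2}$, and $V$ is supported in $\{|x|\le NY\}$.

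\emph{Step 3: the waves leave.} Let $\Gamma_\pm:=\{(\s,x):\pm y\ge\s-14Y\}$. We claim that
\begin{equation}
\supp W^{(m)}_n\subset\Gamma_\pm\qquad\text{if }\pm n>0.\label{out}
\end{equation}
This holds for $m=0$. If $p+q=n$ and $n\neq0$, then $p$ or $q$ has the sign of $n$. By induction, the $n$-th mode of $\Ll W^{(m)}+\Bl(W^{(m)},W^{(m)})$ is thus supported in $\Gamma_\pm$. Transport with velocity $nv$ preserves $\Gamma_\pm$, because $|n|\ge1$. This proves \eqref{out}. In particular, at $\s=S$ every nonzero mode is supported in $\{|y|\ge2Y\}$.

\emph{Step 4: the zero mode.} We have
\begin{equation}
W_0^{(m+1)}(\s)=w+\int_0^\s\big(\Ll W^{(m)}+\Bl(W^{(m)},W^{(m)})\big)_0\,d\s'.\label{zero}
\end{equation}
The operator $\Ll$ does not mix modes, and $S\ld N^2b^2=16N^{\kappa+16}a$. By induction, $W_0^{(m)}=O(N^{\kappa+16}a)$. The contribution of $\Ll$ to \eqref{zero} is therefore
\[
O(\epsilon N^{\kappa+16}a)=O(a/N).
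\]
By \eqref{LB} and \eqref{Pic}, replacing $W^{(m)}$ by $W^{(0)}$ in the term $\Bl$ changes \eqref{zero} by $O(S\ld N^2\epsilon b^2)=O(a/N)$.

Since $\nu_1+\nu_{-1}-\nu_0=0$, the definition of $\Bl$ gives
\[
\Bl(W^{(0)},W^{(0)})_0=2\ld\mu\,W_1^{(0)}W_{-1}^{(0)}+O(N^7b^2).
\]
Here $SN^7b^2\les\ld^{-1}N^{\kappa+21}a\le a/N$. Thus \eqref{dep} and \eqref{zero} show that $W_0(S)=O(a/N)$. We set $w':=\chi(y/Y)\,W_0(S)$.

It remains to check \eqref{c2}. The function $V(t_2)-e^{2\Phi}w$ consists of the two pulses at $\s=0$. The function $V(t_3)-e^{2\Phi}w'$ consists of the nonzero modes at $\s=S$ and of $e^{2\Phi}(W_0(S)-w')$. All these terms are supported in $\Omega\cap\{|y|\ge2Y\}$, where $|e^\Phi|\les N^{1-J}$. This proves \eqref{c2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
In the window $[t_0,t_1]$, set
\[
w_0:=e^{-2\Phi}\big(z(t_0)-z^*(t_0)\big),\qquad\text{so that}\qquad Z(t_0)+e^{2\Phi}w_0=z(t_0)+B(t_0).
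\]
The function $w_0$ is supported in $\{|x|\le2N\}$. By \eqref{zs} and Lemma \ref{lem:gauge}, $w_0=O_{N^6}(a_0)$ with $a_0:=N^{5-L/2}$. We have $a_0\le\ld^{-3}$ for large $L$.

Apply Proposition \ref{prop:coll} successively for $m=0,\dots,J-1$, with
\[
t_2=t_0+mS/\ld,\quad w=w_m,\quad\Ld=N^{6+m/J},\quad R=2\cdot3^mN,\quad a=a_0N^{-m},
\]
and call the output $w_{m+1}$. This is allowed, since $JS/\ld<\tau$ and $2\cdot3^JN\le\rho$ for large $N$. Define $u':=Z+V$ on each of the $J$ intervals $(t_2,t_3]$, and $u':=Z$ on the rest of $(t_0,t_1]$. Do this in every window, and put $u'(0):=z(0)+B(0)$. Since $Z(t_1)=z(t_1)+B(t_1)$, properties (iii) and (iv) hold.

In each window, $u'$ has at most $J+1$ jumps. Each has size $\les N^{2-J}$, by \eqref{c2} and $\|e^{2\Phi}w_J\|_\infty\les N^{2-J}$. There are at most $\ld$ windows. Between the jumps, \eqref{Z} and \eqref{c1} give $|\dt u'-\F(u')|\les\ld N^{2-J}$. Hence
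\[
\Er(u')\les\ld N^{2-J}=N^{-3}(N')^{-L-1}.
\]
Moreover, $u'=O_\ld(N)$, and $u'$ is supported in $\{|x|\le NY\}$. If $L^2\ge A$ and $N$ is large, $u'$ is therefore $(N',L+1)$-admissible.

Finally, $h:=u'-u-B$ is supported in $\{|x|\le NY\}$. By \eqref{moll}, \eqref{zs}, and $V=O_\ld(a_0^{1/2})$,
\[
\|\dx^\gamma h\|_\infty\les N^{3-L/4}\ld^{|\gamma|}\qquad(|\gamma|\le2L).
\]
For $s\le L/(8A)$ we have $\ld^s\le N^{L/8}$. If $L_*$ is large in terms of $d$ and $\kappa$, it follows that
\[
\sup_t\|h(t)\|_{H^{s,\vt}}+[h]_0+[h]_1\les N^{-2}.
\]
Together with Lemma \ref{lem:amp} and $G\le2L\log N'$, this proves (i) and (ii).
\end{proof}

\section{Non-uniqueness for indefinite dispersion}\label{sec:nonuniq}

We first iterate Proposition \ref{prop:step}, alternating the two directions. The new pulses then cross the preceding amplifier transversally. They run along the amplifier built two steps earlier, but its gain is negligible at the new scale.

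\begin{proposition}\label{prop:iter}
Let $s\in\N$, and let $L\ge\max(L_*,4C_0,8As)$ be an integer. Let $N\ge\max(4,N_*(L))$ be a power of $2$, and let $T\in\tau\N$ with $T\le1$. To every $(N,L)$-admissible path $f$ with
\begin{equation}
[f]_0+[f]_1+1\le\tfrac12\log N\label{start}
\end{equation}
we can assign a solution $u\in C^\infty([0,T];H^{\infty,\vt})$ to \eqref{NLS1} with these properties.
\begin{enumerate}
\item[(i)] $\sup_t\|u(t)-f(t)\|_{H^{s,\vt}}\le2/N$.
\item[(ii)] On each window of length $\tau$, $u$ depends only on the restriction of $f$ to that window.
\item[(iii)] If $\wt f$ is another such path, with solution $\wt u$, and $t\in\tau\Z\cap[0,T]$, then
\[
\wt u(t)-u(t)=\lim_{m\to\infty}K_m*\dots*K_0*\big(\wt f(t)-f(t)\big)\qquad\text{in }H^\infty.
\]
The kernels $K_m$ do not depend on the paths and have integral $1$. The radii of their supports have sum at most $1$.
\end{enumerate}
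\end{proposition}

\begin{proof}
Put $N_0:=N$, $L_0:=L$, and $N_{m+1}:=N_m^{L_m^2}$. Let $L_{m+1}:=L_m+1$ if $N_{m+1}\ge N_*(L_m+1)$, and $L_{m+1}:=L_m$ otherwise. Then $N_m\ge N_*(L_m)$ for all $m$, and $L_m\to\infty$. The window lengths are decreasing powers of $2$, so the windows are nested.

Let $f_0:=f$, and let $f_{m+1}:=f_m'$ be given by Proposition \ref{prop:step} with parameters $N_m,L_m$ and $j\equiv m\pmod2$. Then $f_{m+1}$ is $(N_{m+1},L_{m+1})$-admissible. We must check that $[f_m]_j\le\log N_m$. The step with index $m-1$ uses the other direction, so Proposition \ref{prop:step} (ii) gives
\[
[f_m]_j\le[f]_j+\sum_{l<m}N_l^{-1}+C_0\sum_{l\le m-2}L_l\log N_{l+1}.
\]
We have $L_l\log N_{l+1}=L_lL_{l+1}^{-2}\log N_{l+2}\le L^{-1}\log N_{l+2}$. The last sum is thus at most $2L^{-1}\log N_m$. By \eqref{start} and $L\ge4C_0$, we get $[f_m]_j\le\log N_m$.

Since $L_m\to\infty$, Proposition \ref{prop:step} (i) shows that $f_m$ converges in every $H^{s',\vt}$, uniformly in $t$. The limit $u$ satisfies (i). As $\Er(f_m)\to0$, we have $u(t')-u(t)=\int_t^{t'}\F(u)\,dt''$ for all $t,t'$. Hence $u$ is continuous in $t$, and then smooth in $t$, with values in $H^{\infty,\vt}$, and it solves \eqref{NLS1}. Properties (ii) and (iii) follow from Proposition \ref{prop:step} (iii) and (iv), because the windows are nested.
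\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the scaling $u\mapsto u(Tt,\sqrt Tx)$, we may assume $T=1$. Fix $L$ as in Proposition \ref{prop:iter}, and let $f:=\chi(3|x|/N)u_*$. Since $u_*$ is a Schwartz solution, $\Er(f)\les N^{-L-1}$. The $C^m$ norms of $f$ and the numbers $[f]_j$ are bounded independently of $N$.

For large $N$, choose $t_*\in\tau\Z$ with $[t_*-\tau,t_*+\tau]\subset I$. Take $\varphi\in C_c^\infty(\{|x|<1\})$ with $\int\varphi=1$, and change $f$ at the single time $t_*$:
\[
f_\zeta(t):=f(t)\quad(t\ne t_*),\qquad f_\zeta(t_*):=f(t_*)+\zeta N^{-L-1}\varphi.
\]
For large $N$, all $f_\zeta$ with $\zeta\in[0,1]$ are $(N,L)$-admissible and satisfy \eqref{start}. Let $u_\zeta$ be the solutions given by Proposition \ref{prop:iter}. They satisfy (i) if $N$ is large.

The set $[0,1]\setminus(t_*-\tau,t_*+\tau)$ is a union of windows on which $f_\zeta$ does not depend on $\zeta$. This gives (ii). Moreover,
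\[
u_\zeta(t_*)-u_0(t_*)=\zeta g,\qquad g:=N^{-L-1}\lim_{m\to\infty}K_m*\dots*K_0*\varphi.
\]
The function $g$ is smooth and supported in $\{|x|\le2\}$, and $\int g=N^{-L-1}\ne0$. This gives (iii).

For the density statement, let $\phi\in C_c^\infty(\R^d)$. Define $\phi^{(0)}:=\phi$ and $\phi^{(m+1)}:=\phi+\int_0^t\F(\phi^{(m)})\,dt'$. Then $f:=\phi^{(L)}$ is a polynomial in $t$ with coefficients in $C_c^\infty$, and $|\dt f-\F(f)|\les t^L$. On the interval $[0,1/N]$ we have $\Er(f)\les N^{-L-1}$. The argument above, with $T=1/N$ and $t_*=T/2$, gives a continuum of solutions with a common initial value. This value is within $2/N$ of $\phi$ in $H^{s,\vt}$. Since $s$ is arbitrary and $C_c^\infty$ is dense in $H^{\infty,\vt}$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Chr}]
If $u$ solves \eqref{NLS1} with $M(\nabla u,\nabla u)=\frac12(\cb\cdot\nabla u)^2$, then $\cb\cdot\nabla u$ solves \eqref{NLS2}. The symbol of $\cb\cdot\nabla$ vanishes only on a set of measure zero. Hence $\cb\cdot\nabla g\ne0$, and $\cb\cdot\nabla$ has dense range in $H^\infty$. The claims now follow from Theorem \ref{thm:main}.
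\end{proof}

\section{Uniqueness for definite dispersion}\label{sec:def}

The reason for Theorem \ref{thm:def} is that every solution is the boundary value of a function holomorphic in time. For first order equations, uniqueness is obtained from complex-analytic structure in \cite{Met85}.

\begin{proof}[Proof of Theorem \ref{thm:def}]
Reversing time if necessary, we may assume $P\ge0$. Write \eqref{holo} as $\dt u=\mathcal G(u)$, and put $r:=s-\alpha>\frac d2+\beta$. Let $u,\wt u$ be the two solutions. They belong to $C^1([0,T];H^r)$.

Consider the parabolic equation
\[
\pd_\s U=-i\mathcal G(U)=-P(D)U-i\Nl(U).
\]
The map $\Nl$ is a continuous polynomial from $H^r$ to $H^{r-\beta}$, and from $H^s$ to $H^{s-\beta}$. For $0<\s\le1$, the operator $e^{-\s P(D)}$ gains $\beta$ derivatives with norm $\les\s^{-\beta/\alpha}$. Since $\beta<\alpha$, the contraction mapping theorem gives a flow $S_\s$, $0\le\s\le\s_0$, on open balls of $H^r$ and $H^s$ that contain all $u(t)$ and $\wt u(t)$. The map $S_\s$ is a uniform limit of Picard iterates, which are polynomials in the datum. So $S_\s$ is holomorphic on the ball of $H^r$, and its derivative $dS_\s(\phi)$ is $\C$-linear.

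For $\phi$ in the ball of $H^s$, differentiate $S_{\s+h}(\phi)=S_\s(S_h(\phi))$ in $H^r$ at $h=0$. This gives $\pd_\s S_\s(\phi)=dS_\s(\phi)[-i\mathcal G(\phi)]$. Therefore $U(t,\s):=S_\s(u(t))$ satisfies
\[
\pd_\s U=-i\,dS_\s(u(t))[\dt u(t)]=-i\,\dt U.
\]
Thus $U$ is an $H^r$-valued holomorphic function of $t-i\s$ on $(0,T)\times(0,\s_0)$, continuous up to the boundary. The same holds for $\wt U(t,\s):=S_\s(\wt u(t))$.

If $u(t_0)=\wt u(t_0)$, then $U-\wt U$ vanishes on the segment $\{t_0\}\times[0,\s_0]$. By the identity theorem, together with Schwarz reflection if $t_0\in\{0,T\}$, it vanishes identically. Setting $\s=0$ gives $u=\wt u$.
\end{proof}

\begin{remark}
Let $d=1$, and suppose that $u(0)$ has Fourier support in $[0,\infty)$. Then so does $S_\s(u(0))$. Applying the last step to the negative frequency part of $U$, we see that $u(t)$ has the same property for all $t$. Hence, for \eqref{fNLS} with $\beta<\alpha$ and such data, the restriction to the Fourier half-line in \cite{KoOk26a,NaWa25} excludes no solution in $C([0,T];H^s)$.
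\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
If $Q$ is definite, apply Theorem \ref{thm:def} with $\alpha=2$ and $\beta=1$. If $M=cQ$ with $c\ne0$, then $e^{-icu}-1$ solves the linear equation $\dt w=i\Delta_Qw$, and uniqueness follows. The case $M=0$ is linear.

Let $Q$ be indefinite, and split $\R^d=E_+\oplus E_-$ into its positive and negative spectral subspaces. If $e_\pm\in E_\pm$ and $Q(e_\pm,e_\pm)=\pm1$, then $e_++e_-$ and $e_+-e_-$ are null vectors of $Q$. So if $M$ vanishes on the null cone of $Q$, then $M(e_+,e_-)=0$ and $M(e_+,e_+)=-M(e_-,e_-)$ for all such pairs. This means $M\in\C Q$.

Hence, if $M\notin\C Q$, then $M(\xi,\xi)\ne0$ on a nonempty open subset of the null cone. For $d\ge3$ this subset contains two independent vectors, and for $d=2$ it does so by assumption. Thus \eqref{cond} holds and Theorem \ref{thm:main} applies. For \eqref{NLS2} we use Corollary \ref{cor:Chr}, noting that a matrix of rank one is not a multiple of $Q$.
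\end{proof}

\section{Uniqueness on the real line}\label{sec:line}

On the line, a gauge transformation as in \cite{HaOz94} removes the first order term. The gauge is unbounded when the Mizohata condition fails, so we need a uniqueness result for growing solutions. We obtain it by estimating positive frequencies backward in time and negative frequencies forward in time, following an idea of \cite{KPV03}.

\begin{lemma}\label{lem:Tych}
Let $W:[0,T]\times\R\to\C^2$ be smooth, with all derivatives bounded by constant multiples of $e^{|x|/2}$. If
\[
|\dt W-i\dx^2W|\le C_1|W|\qquad\text{and}\qquad W(0)=0,
\]
then $W=0$.
\end{lemma}

\begin{proof}
It suffices to treat $T$ small depending only on $C_1$, and then repeat the argument. Let $X:=\psi W$, where $\psi$ is smooth, equals $1$ for $x\le0$, and vanishes for $x\ge1$. Then $|\dt X-i\dx^2X|\le C_1|X|+H$ for some $H\in L^\infty_tL^2_x$.

Put $\omega(x):=(1+e^{-x})^{-1}$ and $p:=\omega'/\omega=1-\omega$. For $c>0$, define
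\[
g(t,x):=\omega(x)\,e^{-i(cx/2+c^2t/4)}\,X\big(t,x-c(T-t)\big).
\]
Then $g\in C^1([0,T];H^\infty)$ and $g(0)=0$. By Galilean invariance,
\[
\dt g=i\dx^2g+2pDg+h,\qquad\|h(t)\|_{L^2}\les\|g(t)\|_{L^2}+\|H(t)\|_{L^2}.
\]
Here and below, the constants depend only on $C_1$, and in particular not on $c$.

Take smooth real functions $\chi_\pm$ with $\chi_+^2+\chi_-^2=1$ and $\chi_\pm(\xi)=0$ for $\pm\xi\le-1$. Since $\pm p(x)\xi\chi_\pm(\xi)^2\ge-1$, the sharp G\aa rding inequality gives
\[
\pm\frac d{dt}\|\chi_\pm(D)g\|_{L^2}^2\ge-C\big(\|g\|_{L^2}^2+\|H\|_{L^2}^2\big).
\]
Integrate over $[t,T]$ for the upper sign and over $[0,t]$ for the lower sign, and add. For small $T$, we obtain
\[
\sup_t\|g(t)\|_{L^2}\les\|g(T)\|_{L^2}+\|H\|_{L^\infty_tL^2_x}=\|\omega X(T)\|_{L^2}+\|H\|_{L^\infty_tL^2_x}.
\]
The right-hand side is finite and independent of $c$. For $t<T$,
\[
\|g(t)\|_{L^2}=\|\omega(\cdot+c(T-t))X(t)\|_{L^2}\to\|X(t)\|_{L^2}\qquad(c\to\infty).
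\]
Hence $W\in L^\infty_tL^2(\{x<0\})$. By reflection, $W\in L^\infty_tL^2(\R)$. Duhamel's formula and Gronwall's inequality now give $W=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:line}]
Let $u,\wt u$ be smooth solutions with the same initial value. Their difference $f:=u-\wt u$ satisfies
\[
\dt f=i\dx^2f+b_1\dx f+b_2\dx\cj f+b_3f+b_4\cj f.
\]
Each $b_l$ is a polynomial without constant term in $u,\wt u,\dx u,\dx\wt u$ and their conjugates.

Put $\mathbf f:=(f,\ \dx f+\frac{b_2}{2i}\cj f)$. Up to terms bounded by $C|\mathbf f|$, we have
\[
(\dt-i\dx^2)\dx f=b_1\dx^2f+b_2\dx^2\cj f,\qquad(\dt-i\dx^2)(b_2\cj f)=-2ib_2\dx^2\cj f.
\]
Consequently $|\dt\mathbf f-i\dx^2\mathbf f-b_1\dx\mathbf f|\les|\mathbf f|$.

Let $\Psi:=\frac1{2i}\int_0^xb_1\,dy$. Then $|\Psi|\les|x|^{1/2}$, and the same bound holds for its time derivatives. Moreover, $\dt\Psi$ is bounded. Indeed, by \eqref{line}, the time derivative of the linear part of $b_1$ is the $x$-derivative of a bounded function plus an integrable function. The time derivative of the remaining part of $b_1$ is integrable.

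Therefore $W:=e^\Psi\mathbf f$ satisfies
\[
|\dt W-i\dx^2W|\les|W|+\big|\dt\Psi-i\dx^2\Psi-i(\dx\Psi)^2\big|\,|W|\les|W|.
\]
Lemma \ref{lem:Tych} gives $W=0$, and hence $u=\wt u$.
\end{proof}

\appendix

\section{Uniqueness in weighted spaces}\label{app}

The following application of Doi's method \cite{Doi94} shows that the range of $\vt$ in Theorem \ref{thm:main} cannot be enlarged beyond the endpoint.

\begin{proposition}\label{prop:weight}
Let $\vt>\frac12$. Then solutions to \eqref{NLS1} or \eqref{NLS2} in $C([0,T];H^{\infty,\vt})$ are determined by their initial values.
\end{proposition}

\begin{proof}
The difference $f$ of two solutions satisfies $\dt f=i\Delta_Qf+b\cdot\nabla f+b_0f$, with $b,b_0\in C^\infty([0,T];H^{\infty,\vt})$. For $1\le j\le d$, let $\beta_j^0(r)$ be the supremum of $|b(t,x)|$ over $t\in[0,T]$ and $|x_j-r|\le1$. The Sobolev embedding on slabs gives $\jb r^\vt\beta_j^0\in L^2(\R)$, so that $\beta_j^0\in L^1(\R)$. Mollifying $\beta_j^0$, we obtain an integrable function $\beta_j$ with bounded derivatives such that $\beta_j(x_j)\ge|b(t,x)|$.

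For a large constant $C_2$, the symbol
\[
p(x,\xi):=C_2\sum_{j=1}^d\frac{(Q\xi)_j}{\jb\xi}\int_0^{x_j}\beta_j(r)\,dr\in S^0_{1,0}
\]
satisfies $Q\xi\cdot\nabla_xp\ge|b||\xi|-C$. By the sharp G\aa rding inequality,
\[
E(t):=\Re\big(e^{-p}(x,D)f,f\big)+C_3\|f\|_{H^{-1/2}}^2\sim\|f\|_{L^2}^2
\]
for large $C_3$. Up to terms bounded by $C\|f\|_{L^2}^2$, the derivative $E'(t)$ equals $\Re(q(x,D)f,f)$, where
\[
q=-2e^{-p}\big(Q\xi\cdot\nabla_xp+\Im b\cdot\xi\big)\le C.
\]
The same inequality gives $E'\les E$. Since $E(0)=0$, we conclude that $f=0$.
\end{proof}

\end{document}
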